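\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{pro}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\vep}{\varepsilon}
\newcommand{\Cv}{{Cv_p}}
\newcommand{\La}{{\Lambda_p^\vep}}
\newcommand{\ga}{{(\gamma)}}
\DeclareMathOperator{\Ad}{Ad}

\title[Convolutors on semisimple groups]{A characterization of $L^p$ convolutors on noncompact semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a noncompact semisimple Lie group of any real rank, and let $1<p<2$. We prove that a function on $G$ which satisfies a H\"older condition of some positive order in the $L^p$ norm is a convolutor of $L^p(G)$ if and only if it acts boundedly on $L^p(G/U)$ for the unipotent radical $U$ of each maximal parabolic subgroup. In rank one this says that its Fourier transform on the edge of the critical strip is a Euclidean Fourier multiplier. We assume neither $K$-invariance nor a Mikhlin--H\"ormander condition. With one more testing condition, the criterion extends to arbitrary distributions, up to a logarithm of the frequency. For smooth kernels we obtain a characterization by Euclidean multipliers in every rank.
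\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected noncompact semisimple Lie group with finite center, and let $1<p<2$. The Kunze--Stein phenomenon \cite{KS,Co} implies that convolution with a function in $L^p(G)$ is bounded on $L^q(G)$ for $p<q\le2$. This has no analogue on $\R^n$, and it fails for $q=p$. In this paper we identify the obstruction at $q=p$.

The problem has mostly been studied for kernels that are bi-invariant under a maximal compact subgroup $K$, that is, for spherical multipliers on $G/K$. Let $\rho$ be the half sum of the positive roots with multiplicity, and put $\rho_p=(2/p-1)\rho$. Clerc and Stein \cite{CS} showed that an $L^p$ spherical multiplier $m$ is bounded and holomorphic in the tube over the interior of the convex hull of the Weyl orbit of $\rho_p$. Sufficient conditions of Mikhlin--H\"ormander or Marcinkiewicz type were found in \cite{ST,A,I1,I2,MW}. Conditions stated in terms of Euclidean multipliers go back to Giulini, Mauceri and Meda \cite{GMM}.

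In rank one, Wr\'obel \cite{W} proved $L^p$ boundedness when $m(\cdot+i\rho_p)$ is a Fourier multiplier of $L^p(\R)$ and $m$ satisfies a Mikhlin--H\"ormander condition at infinity. He asked whether conditions of the second kind can be removed, and whether there is a characterization like that of Celotto, Meda and Wr\'obel \cite{CMW} on homogeneous trees. Much less is known without bi-invariance. Herz's majorization principle \cite{He} handles nonnegative kernels, and Ricci and Wr\'obel \cite{RW} proved a multiplier theorem for a fixed $K$-type on $SL(2,\R)$.

We give necessary and sufficient conditions in every rank, for kernels with no invariance. Write $G=KAN$, let $\alpha_1,\dots,\alpha_\ell$ be the simple roots, and put $\Delta=\{1,\dots,\ell\}$. For $I\subset\Delta$ let $M_IA_IN_I$ be the standard parabolic subgroup whose Levi factor has the simple roots $\alpha_i$, $i\in I$. Thus $N_\emptyset=N$ and $N_\Delta=\{e\}$, and the groups $N_{(j)}=N_{\Delta\setminus\{j\}}$ are the unipotent radicals of the maximal parabolic subgroups. Let $\|k\|_{G/N_I}\in[0,\infty]$ be the norm of
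\[
f\mapsto k*f=\int_G k(g)\,f(g^{-1}\,\cdot)\,dg
\]
on $L^p(G/N_I)$, for the invariant measure. When $I=\Delta$ we write $\|k\|_\Cv$, and we call $k$ a convolutor if this is finite. For $0<\vep<1$ let $\La$ be the space defined by the norm
\[
\|k\|_\La=\|k\|_p+\sup_{X\in\fg,\ 0<|X|\le1}|X|^{-\vep}\,\|k(\cdot\exp X)-k\|_p .
\]

\begin{theorem}\label{t:main}
Let $1<p<2$, $0<\vep<1$ and $k\in\La$. Then $k$ is a convolutor of $L^p(G)$ if and only if it is bounded on $L^p(G/N_{(j)})$ for $j=1,\dots,\ell$. More precisely,
\[
\max_j\|k\|_{G/N_{(j)}}\le\|k\|_\Cv\le(2^\ell-1)\max_j\|k\|_{G/N_{(j)}}+C\|k\|_\La .
\]
\end{theorem}

The assumption $k\in\La$ only restricts local regularity. Indeed, if $k$ is any convolutor, then $k*\psi\in\La$ for every $\psi\in C_c^1(G)$.

Boundedness on $G/N$ is a Euclidean condition. For $\zeta\in\fa^*_{\mathbb C}$ let $m_k(\zeta)$ be the integral operator on $K$ with kernel
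\[
(u,v)\mapsto\int_A\int_N k(uanv^{-1})\,a^{\rho-i\zeta}\,dn\,da .
\]
This is the Fourier transform of $k$ in the principal series. For bi-invariant $k$ it is the spherical transform times the projection onto the constants. For $k\in L^p(G)$ the boundary value $m_k(\cdot+i\rho_p)$ is defined by Lemma \ref{l:size}(a) and the Hausdorff--Young inequality. Its norm as a Fourier multiplier of $L^p(A;L^p(K))$, denoted by $\|\cdot\|_{\mathcal M_p}$, equals $\|k\|_{G/N}$. In rank one we thus obtain a counterpart of the theorem in \cite{CMW}.

\begin{cor}\label{c:rankone}
Let $G$ have real rank one, $1<p<2$ and $k\in\La$. Then $k$ is a convolutor of $L^p(G)$ if and only if $m_k(\cdot+i\rho_p)$ is an $L^p$ Fourier multiplier, and
\[
\|m_k(\cdot+i\rho_p)\|_{\mathcal M_p}\le\|k\|_\Cv\le\|m_k(\cdot+i\rho_p)\|_{\mathcal M_p}+C\|k\|_\La .
\]
\end{cor}

For example, a function in $\La$ on $SL(2,\R)$ is a convolutor exactly when it acts boundedly on $L^p(\R^2)$ through the linear action.

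Our second goal is to treat kernels with arbitrary singularities. Put $|H|=\max_j|\alpha_j(H)|$ for $H\in\fa$, and let $A_1=\{a\in A:|\log a|<1\}$. The set $\Sigma=KA_1N$ is a neighborhood of fixed width of one horocycle. For a distribution $k$ let
\[
\|k\|_\Sigma=\sup\{\|k*f\|_p:f\in C_c^\infty(\Sigma),\ \|f\|_p\le1\}.
\]
Let $\psi_t\ge0$, $0<t\le1/2$, be a standard smooth approximate identity at scale $t$, so that $\|k\|_\Cv=\sup_t\|k*\psi_t\|_\Cv$. If $\|k\|_\Sigma<\infty$, then $k*\psi_t\in L^p(G)$, and we define $\|k\|_{G/N_{(j)}}=\sup_t\|k*\psi_t\|_{G/N_{(j)}}$.

\begin{theorem}\label{t:log}
Let $1<p<2$ and let $k$ be a distribution on $G$. If $k$ is a convolutor, then $\|k\|_\Sigma$ and all $\|k\|_{G/N_{(j)}}$ are at most $\|k\|_\Cv$. Conversely, if these quantities are finite, then for $0<t\le1/2$
\[
\|k*\psi_t\|_\Cv\le(2^\ell-1)\max_j\|k\|_{G/N_{(j)}}+C\,|\log t|^{\ell/p'}\,\|k\|_\Sigma .
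\]
\end{theorem}

In particular, in rank one and up to this logarithm, a spherical multiplier operator is bounded on $L^p$ if and only if $m(\cdot+i\rho_p)$ is a multiplier of $L^p(\R)$ and the operator is bounded on functions supported between two fixed parallel horospheres.

In higher rank the quotients $G/N_{(j)}$ are not Euclidean. At the cost of finitely many derivatives we can replace them by Euclidean data. Let $W^{L,p}$, $L\le\infty$, be the Sobolev spaces defined by left-invariant derivatives. For $k\in W^{\infty,p}$ and $v\in K$ put
\[
\kappa_{I,v}(u,m,a)=a^{2\rho/p}\int_{N_I}k(umanv^{-1})\,dn,\qquad (u,m,a)\in K\times M_I\times A_I .
\]
Let $[k]_I$ be the supremum over $v$ of the norm of $h\mapsto\kappa_{I,v}*h$ from $L^p(A_I)$ to $L^p(K\times M_I\times A_I)$, the convolution being taken on $A_I$. This is the norm of a vector-valued Fourier multiplier on $\R^{\ell-|I|}$. Note that $[k]_\Delta=\|k\|_p$.

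\begin{theorem}\label{t:eucl}
Let $1<p<2$. All left-invariant derivatives $Dk$ of a smooth function $k$ are convolutors of $L^p(G)$ if and only if $k\in W^{\infty,p}$ and $[Dk]_I<\infty$ for all $D$ and $I$. Moreover, there is $L$ such that for $k\in W^{\infty,p}$
\[
\|k\|_\Cv\le C\sum_{I}\sum_D[Dk]_I,\qquad \sum_I[k]_I\le C\sum_D\|Dk\|_\Cv ,
\]
where $D$ runs over the products of at most $L$ elements of a basis of $\fg$.
\end{theorem}

Our last result determines how much decay allows the principal series alone to decide boundedness. Let $[g]_+\in\overline{A^+}$ denote the Cartan component of $g$, and let $\nabla$ be the left-invariant gradient.

\begin{theorem}\label{t:vertex}
Let $1<p<2$, and let $k\in C^1(G)$ satisfy
\begin{equation}\label{e:decay}
|k(g)|+|\nabla k(g)|\le C\,[g]_+^{-2\rho/p}\,(1+|\log[g]_+|)^{-s}.
\end{equation}
If $s>\ell-1/p'$, then $k$ is a convolutor of $L^p(G)$ if and only if $m_k(\cdot+i\rho_p)$ is an $L^p$ Fourier multiplier. For each $\ell\ge2$ and each rational $p\in(1,2)$ there is a group of rank $\ell$ on which this fails for $s=\ell-1/p'$.
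\end{theorem}

The arguments in \cite{I1,CMW,MW,W} transfer estimates from $A$ and integrate absolute values over the nilpotent group. This is not enough here, since $a^{2\rho/p}k(a)$ need not be a convolutor on $A$; see Remark \ref{r:profile}. We use cancellation on $N$ instead. Much as in the $T(1)$ theorem \cite{DJ}, we subtract from the operator pieces that reproduce its means over the groups $N_{(j)}$. These means are Harish-Chandra's constant terms. In the remainder, distant horocycles give almost orthogonal contributions, so that an $L^p$ norm on $A$ replaces the $L^1$ norm in Herz's estimate. To prove the orthogonality we use the iteration method of Christ \cite{Ch} and of Ricci and Stein \cite{RS1,RS2}.

We do not decide whether $\vep=0$ is allowed in Theorem \ref{t:main}, or whether the logarithm in Theorem \ref{t:log} is needed. Nor do we describe the condition $\|k\|_\Sigma<\infty$ explicitly. It includes the problem of local boundedness.

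Section \ref{s:back} fixes notation and rewrites convolution in Iwasawa coordinates. In Section \ref{s:parts} we split the kernel into a constant part and a cuspidal part and estimate both. The theorems are proved in Section \ref{s:proofs}.

Throughout, $1<p<2$. The case $p>2$ follows by duality, with $k(g^{-1})$ in place of $k(g)$. The letters $C$ and $c$ denote positive constants that may change between occurrences and depend only on $G$ and the fixed parameters. We write $X\lesssim Y$ for $X\le CY$.

\section{Background and preliminary results}\label{s:back}

\subsection{Preliminaries on semisimple groups}
Our references for the facts recalled here are \cite{GV,H,Wa}. Write $g\in K\exp H(g)\,n(g)$ for the Iwasawa decomposition. Haar measure is $a^{2\rho}\,du\,da\,dn$ in the coordinates $g=uan$, and $K$ has mass one. Let $\theta$ be the Cartan involution, and give $\fg$ the associated inner product.

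For $n\in N$ let $\|n\|$ be the Hilbert--Schmidt norm of $\Ad n$. It is submultiplicative, and each of $\|n\|$ and $2+|\log n|$ is bounded by a power of the other. The function $P(n)=e^{-\rho(H(\theta n^{-1}))}$ satisfies
\begin{equation}\label{e:P}
P\le1,\qquad P(n)\lesssim\|n\|^{-c},\qquad P^q\in L^1(N)\quad\text{for }q>1 .
\end{equation}
For $a\in A$ and $n\in N$ we have
\begin{equation}\label{e:CI}
\begin{gathered}
a^\rho\le P(n)\,[an]_+^{\rho},\qquad |\log a|\lesssim|\log[an]_+|,\\
|\log[an]_+-\log[a]_+|\lesssim\log\|n\|.
\end{gathered}
\end{equation}
The first two bounds hold because $H(g)$ lies in the convex hull of the Weyl orbit of $\log[g]_+$. For the first, apply this to $g=\theta(n^{-1})a$, which has the same Cartan component as $an$. The third is the Lipschitz property of the Cartan projection.

\begin{lem}\label{l:P}
If $0\le\beta<1$, then $\sup_{g\in G}\int_KP(n(gv))^{-\beta}\,dv<\infty$.
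\end{lem}

\begin{proof}
Let $b=[g]_+$. By \eqref{e:CI} the integral is at most $b^{\beta\rho}\int_Ke^{-\beta\rho(H(bv))}dv$. The usual passage from $K$ to $\overline N=\theta N$ turns this into a constant times
\[
\int_{\overline N}e^{-\beta\rho(H(b\bar nb^{-1}))}\,e^{-(2-\beta)\rho(H(\bar n))}\,d\bar n .
\]
By \eqref{e:P} the first factor is at most $1$ and the second is integrable.
\end{proof}

Put $A^I=A\cap M_I$ and $N^I=N\cap M_I$. Then $A=A^IA_I$, the group $A_I$ centralizes $M_I$, and $N=N^IN_I$ with $N_I$ normal. The groups $A^I$ and $N^I$ are Iwasawa subgroups of $M_I$, and the restriction of $\rho$ to $A^I$ is the corresponding half sum. Thus \eqref{e:P} and \eqref{e:CI} also hold in $M_I$.

\subsection{Dilations and constant terms}
For $z\in[0,\infty)^\ell$ let $\sigma_z$ be the endomorphism of $N$ whose differential multiplies the root space of $\sum n_j\alpha_j$ by $\prod z_j^{n_j}$, where $0^0=1$. Then $\sigma_z\sigma_{z'}=\sigma_{zz'}$. Also $\|\sigma_zn\|\le\|n\|$ for $z\in[0,1]^\ell$, since the blocks of $\Ad n$ are multiplied by monomials in $z$.

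We let $\sigma_z$ act on finite measures by push-forward. For $b\in A$ we write $\Psi^b$ for the push-forward of $\Psi$ under $n\mapsto b^{-1}nb$. This is $\sigma_z\Psi$ with $z_j=b^{-\alpha_j}$. If $z$ is the indicator function of $I$, then $\sigma_z$ is the projection of $N$ onto $N^I$ with kernel $N_I$, and we denote its action on measures by $E_I$. Put $E_{(j)}=E_{\Delta\setminus\{j\}}$. The $E_I$ are commuting idempotents that respect convolution.

For $0<\gamma\le1$ and a function $\Psi$ on $N$ let
\[
\|\Psi\|_\ga=\int_N|\Psi(n)|\,\|n\|^\gamma\,dn+\sup_{X\in\fn,\ 0<|X|\le1}|X|^{-\gamma}\|\Psi(\cdot\exp X)-\Psi\|_1 .
\]
We use the same definition on $N^I$, and then $\|E_I\Psi\|_\ga\le\|\Psi\|_\ga$. Suppose that $\|\Psi\|_\ga\le1$ and $R\ge2$. Restrict $\Psi$ to $\{\|n\|\le R\}$ and mollify on the right at scale $1/R$. The resulting function $\Psi_R$ satisfies $\|\Psi_R\|_1\le1$ and, in exponential coordinates,
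\begin{equation}\label{e:approx}
\|\Psi-\Psi_R\|_1\lesssim R^{-\gamma},\quad \operatorname{supp}\Psi_R\subset\{|\log n|\le R^C\},\quad\|\Psi_R\|_{C^1}\le R^C .
\end{equation}

\subsection{Estimates for $L^p$ norms of convolution operators}
By a \emph{family} we mean a measurable family $\Phi=(\Phi_{u,a,v})$ of finite measures on $N$, indexed by $K\times A\times K$, with locally integrable total variation. For $F\in C_c(K\times A\times N)$ set
\[
T_\Phi F(u,a)=\int_K\int_A(\Phi_{u,ab^{-1},v})^b*F(v,b)\,db\,dv .
\]
Here $F(v,b)$ and $T_\Phi F(u,a)$ are functions on $N$. Let $\|T_\Phi\|$ be the norm on $L^p(K\times A\times N)$. For an open set $U\subset A$ let $\|T_\Phi\|_U$ be the norm on functions supported in $K\times U\times N$.

The family of a function $k\in L^p(G)$ is
\[
\Phi_{u,a,v}(n)=a^{2\rho/p}\,k(uanv^{-1}).
\]
It has the required integrability by Lemma \ref{l:size}(a) below. Since
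\[
uan\,(vbn')^{-1}=u\,ab^{-1}\,(bnn'^{-1}b^{-1})\,v^{-1},
\]
the isometry $f\mapsto a^{2\rho/p}f(uan)$ carries $f\mapsto k*f$ into $T_\Phi$. In the same way, the action of $k$ on $L^p(G/N_I)$ becomes $T_{E_I\Phi}$ on $L^p(K\times A\times N^I)$. Replacing $N^I$ by $N$ only tensors this operator with the identity on $L^p(N_I)$. Hence
\begin{equation}\label{e:ident}
\|k\|_{G/N_I}=\|T_{E_I\Phi}\|,\qquad\|k\|_\Cv=\|T_\Phi\| .
\end{equation}
For $I=\emptyset$ the operator is a convolution on $A$ with symbol $m_k(\cdot+i\rho_p)$.

\begin{lem}\label{l:ops}
Let $\Phi$ be a family and $\phi$ a compactly supported probability measure on $N$. Then, for every $I$ and every open $U\subset A$,
\[
\|T_{E_I\Phi}\|_U\le\|T_\Phi\|_U,\qquad\|T_{\Phi*\phi}\|_U\le\|T_\Phi\|_U .
\]
\end{lem}

\begin{proof}
If all $z_j>0$, a dilation of the variable in $N$ conjugates $T_{\sigma_z\Phi}$ to $T_\Phi$, so the two have the same norm. Let $z$ tend to the indicator function of $I$. By dominated convergence $\langle T_{\sigma_z\Phi}F,F'\rangle\to\langle T_{E_I\Phi}F,F'\rangle$ for $F,F'\in C_c$. This proves the first inequality. For the second, $T_{\Phi*\phi}$ is $T_\Phi$ preceded by the contraction $F(v,b)\mapsto\phi^b*F(v,b)$.
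\end{proof}

We measure the size of a family of functions by
\[
\mathcal N_\gamma(\Phi)=\bigg(\int_K\Big(\int_{K\times A}\|\Phi_{u,a,v}\|_\ga^p\,du\,da\Big)^{p'/p}dv\bigg)^{1/p'} .
\]

\begin{lem}\label{l:size}
Let $\Phi$ be the family of $k$.
\begin{enumerate}
\item[(a)] If $p\le r<p'$ and $\gamma\ge0$ is small enough, then the function
\[
w_k(v)=\bigg(\int_{K\times A}\Big(\int_N|\Phi_{u,a,v}(n)|\,\|n\|^\gamma dn\Big)^pdu\,da\bigg)^{1/p}
\]
satisfies $\|w_k\|_{L^r(K)}\lesssim\|k\|_p$.
\item[(b)] For each $\vep\in(0,1)$ there is $\gamma>0$ such that $\mathcal N_\gamma(\Phi)\lesssim\|k\|_\La$.
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $\beta$ with $1/p'<\beta<1/r$. By \eqref{e:P}, the function $\|n\|^\gamma P(n)^\beta$ is in $L^{p'}(N)$ for small $\gamma$. H\"older's inequality on $N$ gives
\[
w_k(v)^p\lesssim\int_G|k(g)|^p\,P(n(gv))^{-\beta p}\,dg .
\]
Take the norm in $L^{r/p}(K)$ and use Minkowski's inequality. Since $\beta r<1$, Lemma \ref{l:P} gives the claim.

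(b) Let $d=\dim K$ and fix $0<\eta<\min(\vep/2,1/p')$. Choose $r\in[p,p')$ with $1/r-\eta(1-\eta)/d\le1/p'$, and define $r_1<\infty$ by $1/r_1=1/r-\eta/d$. Take $\gamma\in(0,\eta]$ as in (a).

Suppose first that $k\in W^{1,p}$. For $y\in K$ we have $w_k(yv)=w_{k(\cdot\,y^{-1})}(v)$, and $w_k(v)$ is a seminorm in $k$. Applying (a) to differences gives $\|w_k\|_{W^{1,r}(K)}\lesssim\|k\|_{W^{1,p}}$. By the Gagliardo--Nirenberg inequality,
\[
\|w_k\|_{r_1}\lesssim\|k\|_p^{1-\eta}\|k\|_{W^{1,p}}^\eta .
\]
The left-invariant derivative of $\Phi_{u,a,v}$ along $X\in\fn$ belongs to the family of $(\Ad(v)X)k$. Moreover,
\[
\|\Psi(\cdot\exp X)-\Psi\|_1\lesssim|X|^\eta\,\|\Psi\|_1^{1-\eta}\|\nabla\Psi\|_1^\eta .
\]
Since $(1-\eta)/r_1+\eta/r\le1/p'$, H\"older's inequality yields
\begin{equation}\label{e:GN}
\mathcal N_\gamma(\Phi)\lesssim\big\|w_k^{1-\eta}\,w_{|k|+|\nabla k|}^{\eta}\big\|_{p'}\lesssim\|k\|_p^{1-2\eta}\|k\|_{W^{1,p}}^{2\eta}.
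\end{equation}
If $\|k\|_\La\le1$, the differences of the functions $k*\psi_{2^{-i}}$ give a decomposition $k=\sum_{i\ge1}k_i$ with $\|k_i\|_p\lesssim2^{-i\vep}$ and $\|k_i\|_{W^{1,p}}\lesssim2^{i(1-\vep)}$. As $2\eta<\vep$, the bounds \eqref{e:GN} for the $k_i$ are summable.
\end{proof}

\section{Estimates for constant and cuspidal parts of the kernel}\label{s:parts}

Let $I\ne\emptyset$. We call $\Psi\in L^1(N^I)$ \emph{cuspidal} if $E_{(i)}\Psi=0$ for all $i\in I$. For $I=\Delta$ this means that $\Psi$ has integral zero over almost every coset of each $N_{(j)}$. We split a family into a cuspidal part and a part controlled by its constant terms. The two parts need not be families of functions on $G$, which is why we work with general families.

\subsection{The constant part}

\begin{pro}\label{p:const}
For $I\ne\emptyset$ there is a bounded linear map $Q_I$ on $L^1(N^I)$, with cuspidal range, which is bounded for each norm $\|\cdot\|_\ga$. For every family $\Phi$ of functions on $N$ it satisfies
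\[
\|T_{E_I\Phi}\|\le\|T_{Q_IE_I\Phi}\|+(2^{|I|}-1)\max_{i\in I}\|T_{E_{I\setminus\{i\}}\Phi}\| .
\]
Moreover, $\|T_{Q_\Delta\Phi}\|_U\le2^\ell\|T_\Phi\|_U$ for open $U\subset A$.
\end{pro}

\begin{proof}
Number the roots so that $I=\{1,\dots,q\}$. For $i\in I$ fix a probability measure $\phi_i$ with smooth compactly supported density on the group $N^I\cap N_{(i)}$. Put
\[
S_i\Psi=(E_{(i)}\Psi)*\phi_i,\qquad Q_I=(1-S_q)\cdots(1-S_1).
\]
Since $E_{(i)}\phi_i=\delta_e$, we have $E_{(i)}(1-S_i)=0$. Since $E_{(i)}S_j\Psi=(E_{(j)}E_{(i)}\Psi)*E_{(i)}\phi_j$, each $S_j$ preserves the kernel of $E_{(i)}$. Hence $Q_I\Psi$ is cuspidal.

Write elements of $N^I$ as $n=n'n''$ with $n'\in N^{I\setminus\{i\}}$ and $n''\in N^I\cap N_{(i)}$. Then $S_i\Psi(n)=E_{(i)}\Psi(n')\,\phi_i(n'')$. Right multiplication by $y=y'y''$ sends $(n',n'')$ to $(n'y',\,y'^{-1}n''y'y'')$. As $\phi_i$ is smooth and compactly supported, it follows that $\|S_i\Psi\|_\ga\lesssim\|\Psi\|_\ga$.

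By Lemma \ref{l:ops}, $\|T_{S_i\Psi}\|_U\le\|T_{E_{(i)}\Psi}\|_U\le\|T_\Psi\|_U$ for every family $\Psi$. This gives the last assertion. Together with the identity
\[
1-Q_I=\sum_{i=1}^q(1-S_q)\cdots(1-S_{i+1})S_i
\]
it also gives the displayed inequality.
\end{proof}

\subsection{The cuspidal part}
We state the results of this subsection for $A$ and $N$. They apply equally to $A^I$ and $N^I$. Let $\lambda(\Psi)$ denote left convolution by $\Psi$ on $L^2(N)$.

\begin{lem}\label{l:orth}
Let $0<\gamma\le1$. If $\Psi$ and $\Theta$ are cuspidal, then
\[
\|\lambda(\Theta^b)^*\lambda(\Psi^a)\|\lesssim e^{-c|\log a-\log b|}\,\|\Psi\|_\ga\|\Theta\|_\ga,\qquad a,b\in A .
\]
\end{lem}

\begin{proof}
Normalize both norms to be $1$. Applying a common dilation, we replace $\Psi^a$ and $\Theta^b$ by $\sigma_z\Psi$ and $\sigma_{z'}\Theta$, where $(z,z')$ lies in the compact set
\[
Z=\{(z,z')\in[0,1]^{2\ell}:\max(z_j,z_j')=1\text{ for all }j\}.
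\]
The smallest coordinate of $(z,z')$ is $\eta=e^{-|\log a-\log b|}$. Taking adjoints if necessary, we may assume that $z_j=\eta$ for some $j$.

Let $d=\dim N$, $V=\lambda(\sigma_z\Psi)$ and $W=\lambda(\sigma_{z'}\Theta)$. Write $\Psi^*(n)=\overline{\Psi(n^{-1})}$. Then
\begin{equation}\label{e:TT}
\|W^*V\|^{2d+1}=\|W^*(VV^*WW^*)^dV\|\le\|\mu*\sigma_z\Psi\|_1,
\end{equation}
where $\mu$ is the $d$-th convolution power of $\sigma_z(\Psi*\Psi^*)*\sigma_{z'}(\Theta*\Theta^*)$. We claim that, uniformly in $(z,z')$,
\begin{equation}\label{e:holder}
\|\mu*\delta_{\exp X}-\mu\|_1\lesssim\min(1,|X|)^c,\qquad X\in\fn .
\end{equation}

Assume this for the moment. Let $z^0$ be $z$ with $z_j$ replaced by $0$. Then $\sigma_{z^0}\Psi=0$, because $\Psi$ is cuspidal. Since the group law is polynomial, we have $|\log(\sigma_z(n)\,\sigma_{z^0}(n)^{-1})|\lesssim\eta\|n\|^C$. Therefore
\begin{align*}
\|\mu*\sigma_z\Psi\|_1&\le\int_N|\Psi(n)|\,\|\mu*\delta_{\sigma_zn}-\mu*\delta_{\sigma_{z^0}n}\|_1\,dn\\
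&\lesssim\int_N|\Psi(n)|\min(1,\eta\|n\|^C)^c\,dn\lesssim\eta^{c'},
\end{align*}
with $c'=\min(c,\gamma/C)$. By \eqref{e:TT} this proves the lemma.

It remains to prove \eqref{e:holder}, and we may assume that $|X|$ is small. Consider the polynomial map
\[
\Pi:N^{2d}\to N,\qquad\Pi(x_1,y_1,\dots,x_d,y_d)=\sigma_z(x_1)\sigma_{z'}(y_1)\cdots\sigma_z(x_d)\sigma_{z'}(y_d).
\]
For $(z,z')\in Z$, each simple root space lies in the Lie algebra of $\sigma_zN$ or of $\sigma_{z'}N$. The simple root spaces generate $\fn$, so these two subgroups generate $N$. The Zariski closures of the sets $(\sigma_zN\cdot\sigma_{z'}N)^i$, $i\ge0$, are irreducible and increase with $i$. Once two consecutive closures coincide, the sequence is constant. Hence the closure with $i=d$ is $N$, and $\Pi$ has full rank at some point.

Work in exponential coordinates and put $J=\det(d\Pi\,d\Pi^{\mathsf T})\ge0$. This is a nonzero polynomial of bounded degree that depends continuously on $(z,z')$. By compactness of $Z$, the size of its largest coefficient is bounded above and below. The sublevel set estimate for polynomials shows that, for $R\ge2$ and $0<\tau<1$, the set $\{J\le2\tau\}$ meets the ball of radius $R^C$ about the origin in measure at most $R^{C'}\tau^c$.

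By \eqref{e:approx}, $\mu$ is within $O(R^{-\gamma})$ in $L^1$ of the push-forward $\Pi_*\omega$ of a function $\omega$ supported in such a ball, with $\|\omega\|_{C^1}\le R^C$. Use a smooth function of $J/\tau$ to write $\omega=\omega_1+\omega_2$, with $\omega_1$ supported in $\{J\le2\tau\}$ and $\omega_2$ in $\{J\ge\tau\}$. Then $\|\omega_1\|_1\lesssim R^C\tau^c$.

On $\{J>0\}$ the left-invariant field $X$ lifts to $Y=d\Pi^{\mathsf T}(d\Pi\,d\Pi^{\mathsf T})^{-1}X$. For a test function $f$ on $N$, integration by parts gives
\[
\Big|\int (Xf)\circ\Pi\;\omega_2\Big|=\Big|\int f\circ\Pi\;\operatorname{div}(\omega_2Y)\Big|\lesssim R^C\tau^{-2}|X|\,\|f\|_\infty .
\]
Thus the left side of \eqref{e:holder} is $O(R^{-\gamma}+R^C\tau^c+R^C\tau^{-2}|X|)$. Take $\tau=|X|^{1/3}$, and let $R$ be a sufficiently small positive power of $1/|X|$.
\end{proof}

\begin{pro}\label{p:cusp}
Let $0<\gamma\le1$. If $\Psi_b$, $b\in A$, are cuspidal and depend measurably on $b$, then
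\begin{equation}\label{e:type}
\Big\|\int_A(\Psi_b)^b*F_b\,db\Big\|_{L^p(N)}^p\lesssim\int_A\|\Psi_b\|_\ga^p\,\|F_b\|_{L^p(N)}^p\,db .
\end{equation}
Consequently, $\|T_\Psi\|\lesssim\mathcal N_\gamma(\Psi)$ for every family $\Psi$ of cuspidal functions.
\end{pro}

\begin{proof}
Moving a scalar factor to $F_b$, we may assume that $\|\Psi_b\|_\ga\le1$. The map $F\mapsto\int(\Psi_b)^b*F_b\,db$ is clearly bounded from $L^1(A\times N)$ to $L^1(N)$. It is bounded from $L^2(A\times N)$ to $L^2(N)$ by Lemma \ref{l:orth} and Schur's test. The Riesz--Thorin theorem gives \eqref{e:type}.

For the last assertion apply \eqref{e:type} for fixed $u,a,v$, and integrate in $u$ and $a$. Minkowski's inequality in $v$ gives
\[
\|T_\Psi F\|_p\lesssim\int_K\Big(\int_{K\times A}\|\Psi_{u,a,v}\|_\ga^p\,du\,da\Big)^{1/p}\|F(v,\cdot)\|_{L^p(A\times N)}\,dv,
\]
and H\"older's inequality finishes the proof.
\end{proof}

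For Theorem \ref{t:log} we also need an approximate reproducing formula.

\begin{lem}\label{l:repr}
Let $0<\gamma\le1$. There are $\gamma'>0$ and, for each $R\ge2$, a cuspidal function $\Theta$ with $\|\Theta\|_1\le2^\ell$ and $\|\Theta\|_\ga\le R^C$, such that
\[
\|\Psi-\Theta^b*\Psi\|_{(\gamma')}\lesssim R^{-c}\|\Psi\|_\ga
\]
for all cuspidal $\Psi$ and all $b\in A_1$.
\end{lem}

\begin{proof}
Take the measures $\phi_j$ from Proposition \ref{p:const} with $I=\Delta$, and put $\phi_{j,R}=\sigma_{(R,\dots,R)}\phi_j$. Let $\chi_R\ge0$ be a mollifier on $N$ at scale $1/R$, and set
\[
\Theta=(\delta_e-\phi_{1,R})*\cdots*(\delta_e-\phi_{\ell,R})*\chi_R .
\]
It is cuspidal because $E_{(j)}$ annihilates the $j$-th factor. The two bounds on $\Theta$ are clear.

Dilations by elements of $A_1$ are uniformly bounded in our norms, so we may take $b=e$. Let $\|\Psi\|_\ga\le1$. Using \eqref{e:approx} with a small power of $R$ in place of $R$, we get $\|\chi_R*\Psi-\Psi\|_1\lesssim R^{-c}$. Next write $n=n''n'$ with $n''\in N_{(j)}$ and $n'\in N^{\Delta\setminus\{j\}}$. Since $E_{(j)}\Psi=0$,
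\begin{align*}
\|\phi_{j,R}*\Psi\|_1&\le\int_N|\Psi(n)|\,\|\phi_{j,R}*\delta_{n''}-\phi_{j,R}\|\,dn\\
&\lesssim\int_N|\Psi(n)|\min(1,\|n\|^C/R)\,dn\lesssim R^{-c}.
\end{align*}
Expanding the product gives $\|\Psi-\Theta*\Psi\|_1\lesssim R^{-c}$. We also have $\|\Psi-\Theta*\Psi\|_\ga\lesssim R^C$. Now use the inequality $\|\cdot\|_{(\eta\gamma)}\lesssim\|\cdot\|_1^{1-\eta}\|\cdot\|_\ga^\eta$ with a small $\eta>0$.
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

In this section $\Phi$ denotes the family of $k$, unless stated otherwise.

\subsection{Proof of Theorem \ref{t:main} and Corollary \ref{c:rankone}}
The first inequality follows from \eqref{e:ident} and Lemma \ref{l:ops}. By \eqref{e:ident} and Proposition \ref{p:const},
\begin{equation}\label{e:split}
\|k\|_\Cv\le(2^\ell-1)\max_j\|k\|_{G/N_{(j)}}+\|T_{Q_\Delta\Phi}\| .
\end{equation}
Take $\gamma$ from Lemma \ref{l:size}(b). Propositions \ref{p:cusp} and \ref{p:const} give
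\[
\|T_{Q_\Delta\Phi}\|\lesssim\mathcal N_\gamma(Q_\Delta\Phi)\lesssim\mathcal N_\gamma(\Phi)\lesssim\|k\|_\La .
\]
This proves the theorem. The corollary is the case $\ell=1$. \qed

\subsection{Proof of Theorem \ref{t:log}}
The first assertion follows from Theorem \ref{t:main}, applied to $k*\psi_t$.

For the converse let $\|k\|_\Sigma=1$. Convolution by $k$ commutes with right translations, so it has norm one on functions supported in any of the sets $\Sigma b=KA_1bN$, $b\in A$. If $B\subset G$ is compact, then $B\Sigma$ is covered by finitely many of these sets. A partition of unity in the variable $a$ therefore gives
\[
\|k*\psi_t\|_\Sigma\lesssim1,\qquad\|k*\psi_t\|_{W^{1,p}}\lesssim\|\psi_t\|_{W^{1,p}}\lesssim t^{-C}.
\]
Let $\Phi$ be the family of $k*\psi_t$ and put $\Psi=Q_\Delta\Phi$. By \eqref{e:split} it suffices to prove that $\|T_\Psi\|\lesssim|\log t|^{\ell/p'}$. By Lemma \ref{l:size}(b) and Proposition \ref{p:const} we know that, for some $\gamma>0$,
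\begin{equation}\label{e:two}
\mathcal N_\gamma(\Psi)\lesssim t^{-C},\qquad\sup_{b\in A}\|T_\Psi\|_{bA_1}\lesssim1 .
\end{equation}

Tile $A$, up to a null set, by the cubes $b_\nu A_1$, $\nu\in\mathbb Z^\ell$, and write $F=\sum_\nu F_\nu$ accordingly. With $\Theta$ from Lemma \ref{l:repr},
\[
T_\Psi F=\sum_\nu\Theta^{b_\nu}*T_\Psi F_\nu+\mathcal EF .
\]
Here $\mathcal EF$ is given by the formula for $T_\Psi F$, with $\Psi_{u,ab^{-1},v}$ replaced, for $b\in b_\nu A_1$, by the cuspidal function
\[
\Psi_{u,ab^{-1},v}-\Theta^{b_\nu b^{-1}}*\Psi_{u,ab^{-1},v}.
\]
Apply \eqref{e:type} with $\gamma'$ and continue as in the proof of Proposition \ref{p:cusp}. Lemma \ref{l:repr} gives $\|\mathcal EF\|_p\lesssim R^{-c}\mathcal N_\gamma(\Psi)\|F\|_p$. By \eqref{e:two} this is $O(\|F\|_p)$ if $R$ is a large fixed power of $1/t$.

For the main term, Lemma \ref{l:orth} and the bounds on $\Theta$ give
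\[
\|\lambda(\Theta^{b_{\nu'}})^*\lambda(\Theta^{b_\nu})\|\lesssim\min\big(1,R^Ce^{-c|\nu-\nu'|}\big).
\]
The sum of the right side over $\nu'$ is $O((\log R)^\ell)$. Hence the map $(f_\nu)\mapsto\sum_\nu\Theta^{b_\nu}*f_\nu$ has norm $O((\log R)^{\ell/2})$ from $L^2(\mathbb Z^\ell\times N)$ to $L^2(N)$. Its norm between the corresponding $L^1$ spaces is at most $2^\ell$. By interpolation and \eqref{e:two},
\[
\Big\|\sum_\nu\Theta^{b_\nu}*T_\Psi F_\nu\Big\|_p\lesssim(\log R)^{\ell/p'}\Big(\sum_\nu\|T_\Psi F_\nu\|_p^p\Big)^{1/p}\lesssim|\log t|^{\ell/p'}\|F\|_p .
\]
This completes the proof. \qed

\subsection{Proof of Theorem \ref{t:eucl}}
For $k\in W^{\infty,p}$, Lemma \ref{l:size}(a) and the Sobolev embedding in $v$ show that $\kappa_{I,v}$ is defined almost everywhere for every $v$.

We use the following consequence of the parametrix construction for a high power of an invariant Laplacian. On any Lie group there are finitely many left-invariant differential operators $D_i$ and functions $\chi_i\in C_c^1$ such that
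\begin{equation}\label{e:param}
f=\sum_i(D_if)*\chi_i
\end{equation}
for all smooth $f$. In particular, if all $Dk$ are convolutors, then $k\in W^{\infty,p}$. It remains to prove the two inequalities.

\smallskip
\noindent\textbf{The second inequality.} By \eqref{e:param} it suffices to show that
\begin{equation}\label{e:nec}
[k*\chi]_I\le C_\chi\|k\|_\Cv,\qquad k\in L^p(G),\quad\chi\in C_c(G).
\end{equation}
The function $f_v(x)=\int_{N_I}\chi(xnv^{-1})\,dn$ is bounded and compactly supported on $G/N_I$, uniformly in $v$. For $h\in C_c(A_I)$ put
\[
f(x)=\int_{A_I}f_v(xb^{-1})\,b^{-2\rho/p}h(b)\,db .
\]
The invariant measure on $G/N_I$ is $a^{2\rho}\,du\,dm\,da$ in the coordinates $x=uma$, so Young's inequality gives $\|f\|_p\le C_\chi\|h\|_p$. Moreover, $a^{2\rho/p}(k*f)(uma)=(\kappa_{I,v}*h)(u,m,a)$, where $\kappa_{I,v}$ is formed from $k*\chi$. Since $\|k\|_{G/N_I}\le\|k\|_\Cv$ by Lemma \ref{l:ops}, we obtain \eqref{e:nec}.

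\smallskip
\noindent\textbf{The first inequality.} Iterating Proposition \ref{p:const} gives
\begin{equation}\label{e:iter}
\|k\|_\Cv\lesssim\|k\|_{G/N}+\sum_{I\ne\emptyset}\|T_{Q_IE_I\Phi}\| .
\end{equation}
By Minkowski's inequality in $v$, the first term is $O([k]_\emptyset)$. Fix $I\ne\emptyset$ and suppose that $\sum_D[Dk]_I\le1$, with $L$ large. We show that $T_{Q_IE_I\Phi}$ has norm $O(1)$ on $L^p(K\times A\times N^I)$. By Minkowski's inequality we may again fix $v$.

For $a'\in A^I$, $a''\in A_I$ and $n\in N^I$ we have
\[
E_I\Phi_{u,a'a'',v}(n)=a'^{\,2\rho/p}\,\kappa_{I,v}(u,a'n,a'').
\]
The group $M_I$ preserves Haar measure on $N_I$. Hence a left-invariant derivative of $\kappa_{I,v}$ in the variable $m$, along $X$, amounts to replacing $k$ by $(\Ad(v)X)k$. By \eqref{e:param} on $N^I$, it is thus enough to treat a family $Q_I(\Psi_{u,a}*\chi)$, where $\chi\in C_c^1(N^I)$,
\[
\Psi_{u,a'a''}(n)=a'^{\,2\rho/p}\kappa(u,a'n,a''),
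\]
and $\kappa$ is a derivative of $\kappa_{I,v}$ of bounded order. We have
\[
Q_I(\Psi_{u,a}*\chi)=\int_{N^I}\Psi_{u,a}(n)\,\Theta_n\,dn,\qquad\Theta_n=Q_I(\delta_n*\chi).
\]
The function $\Theta_n$ is cuspidal, and $\|\Theta_n\|_\ga\lesssim\|n\|^\gamma$.

Since $A_I$ centralizes $N^I$, the contribution of a fixed $n$ to the operator, at the point $(u,a)$, is
\[
\int_{A^I}(\Theta_n)^{b'}*\Big(\int_{A_I}\Psi_{u,a(b'b'')^{-1}}(n)\,F(v,b'b'')\,db''\Big)db' .
\]
Apply \eqref{e:type} for the pair $A^I$, $N^I$, and integrate in $u$ and $a$. We find that this contribution has $L^p$ norm $O(\|n\|^\gamma\,\Gamma(n)\,\|F(v,\cdot)\|_p)$, where
\[
\Gamma(n)^p=\sup_{\|h\|_p\le1}\int_{A^I}a^{2\rho}f_h(an)\,da,\qquad f_h(m)=\|\kappa(\cdot,m,\cdot)*h\|_{L^p(K\times A_I)}^p .
\]
We claim that
\begin{equation}\label{e:Gamma}
\Gamma(n)^p\lesssim P(n)^2\,(1+\log\|n\|)^{\ell}.
\end{equation}
Since $2/p>1$, this and \eqref{e:P} make $\|n\|^\gamma\Gamma(n)$ integrable over $N^I$ for small $\gamma$, which proves the theorem.

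To prove \eqref{e:Gamma}, let $K_I=K\cap M_I$ and note that $f_h$ is left $K_I$-invariant. Put $B=K_I(\overline{A_1}\cap A^I)K_I$ and $f_h^*(m)=\sup_{y\in B}f_h(my)$. The local Sobolev inequality on $M_I$ and our assumption on $k$ give $\int_{M_I}f_h^*\lesssim1$.

Cut the positive chamber of $A^I$ into unit cubes in the coordinates $\alpha_i$, $i\in I$, and call their centers $a_\nu$. Let $Y_\nu$ be the set of elements of $M_I$ whose Cartan component in $M_I$ lies in the $\nu$-th cube. Its measure is comparable to $a_\nu^{2\rho}$. If $m,m'\in Y_\nu$, then $m'\in K_ImB$, and so $f_h(m')\le f_h^*(m)$. Therefore
\[
\sum_\nu a_\nu^{2\rho}\sup_{Y_\nu}f_h\lesssim1 .
\]
Finally, use \eqref{e:CI} in $M_I$. The set of $a\in A^I$ with $an\in Y_\nu$ has measure $O((1+\log\|n\|)^\ell)$, and on this set $a^{2\rho}\lesssim P(n)^2a_\nu^{2\rho}$. Summing over $\nu$ gives \eqref{e:Gamma}. \qed

\subsection{Proof of Theorem \ref{t:vertex}}
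Let $s>\ell-1/p'$. Then $sp>\ell$, so $k\in L^p(G)$, and necessity follows from Lemma \ref{l:ops}. By \eqref{e:decay} and \eqref{e:CI},
\[
|\Phi_{u,a,v}(n)|+|\nabla\Phi_{u,a,v}(n)|\lesssim P(n)^{2/p}(1+|\log a|)^{-s}.
\]
Hence $\|Q_IE_I\Phi_{u,a,v}\|_\ga\lesssim(1+|\log a|)^{-s}$ for small $\gamma$. The operator $T_{Q_IE_I\Phi}$ is a convolution in the variable from $A_I$. Use Minkowski's inequality in that variable and Proposition \ref{p:cusp} for $A^I$, $N^I$. This gives
\[
\|T_{Q_IE_I\Phi}\|\lesssim\int_{A_I}\Big(\int_{A^I}(1+|\log a'a''|)^{-sp}\,da'\Big)^{1/p}da'' .
\]
The right side is finite when $s>\ell-|I|/p'$, hence for every $I\ne\emptyset$. Sufficiency now follows from \eqref{e:iter}.

For the counterexample let $p$ be rational. On $SL(2,\R)$ put
\[
\omega(g)=\tfrac12\big(g_{11}+g_{22}+i(g_{12}-g_{21})\big),\qquad\tau(g)=\log|\omega(g)|\ge0 .
\]
Left and right translations by rotations multiply $\omega$ by unimodular constants, and $|\nabla\omega|\lesssim|\omega|$. Let $a_t=\operatorname{diag}(e^t,e^{-t})$, so that $a_t^{2\rho}=e^{2t}$, and let $n_x$ be the upper unipotent matrix with entry $x$. Then
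\begin{equation}\label{e:omega}
\omega(a_tn_x)=(1+iy)\cosh t,\qquad y=\frac{e^tx}{2\cosh t}.
\end{equation}
Let $G_1$ be a finite cover of $SL(2,\R)$ on which $\omega^{2/p}$ is single-valued. On $G=G_1^\ell$ define
\[
k_s(g)=\omega(g_1)^{-2/p}\prod_{j=2}^\ell|\omega(g_j)|^{-2/p}\,\Big(1+\sum_{j=1}^\ell\tau(g_j)\Big)^{-s}.
\]
This function satisfies \eqref{e:decay}, and $|\nabla k_s|\lesssim|k_s|$.

We compute $\int_N\Phi_{u,a,v}$ for $k_s$ in the variables $y_j$ of \eqref{e:omega}. Each variable contributes the bounded factor $2(e^{t_j}/\cosh t_j)^{2/p-1}$. Since $\int_\R(1+iy)^{-2/p}\,dy=0$, we may subtract from the last factor of $k_s$ its value at $y_1=0$. The difference is $O(\log(1+y_1^2)\,(1+|\log a|)^{-s-1})$, and hence
\[
\Big|\int_N\Phi_{u,a,v}(n)\,dn\Big|\lesssim(1+|\log a|)^{-s-1}.
\]
For $s>\ell-1$ this is integrable over $A$, so $m_{k_s}(\cdot+i\rho_p)$ is a multiplier.

Now let $\ell\ge2$ and $s=\ell-1/p'$. Then $k_s\in L^p(G)$. Suppose that $k_s$ is a convolutor. For a sufficiently small fixed $t$, the function $k=k_s*\psi_t$ satisfies $\operatorname{Re}(k/k_s)\ge1/2$ everywhere, and $[k]_{\{1\}}<\infty$ by \eqref{e:nec}. The argument of $k_s(g)$ depends only on $g_1$. So there is no cancellation in the integral defining $\kappa_{\{1\},e}$, or in its convolution with a function $h\ge0$ on $A_{\{1\}}\cong\R^{\ell-1}$. Taking for $h$ the indicator functions of larger and larger cubes, we obtain
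\begin{align*}
[k]_{\{1\}}^p&\gtrsim\int_{G_1}|\omega(g)|^{-2}\Big(\int_{[0,\infty)^{\ell-1}}(1+\tau(g)+|x|)^{-s}\,dx\Big)^pdg\\
&\gtrsim\int_1^\infty\tau^{(\ell-1-s)p}\,d\tau .
\end{align*}
The last integral diverges because $(\ell-1-s)p=-1$. This contradiction completes the proof. \qed

\begin{remark}\label{r:profile}
Let $\ell\ge1$ and $\ell-1/p'<s\le\ell$. By the first part of Theorem \ref{t:vertex}, the function $k_s$ is a convolutor of $L^p(G)$. However, $a^{2\rho/p}k_s(a)$ is positive and not integrable, so it is not a convolutor of $L^p(A)$. Thus the condition on the kernel that is transferred in \cite{W} is not necessary without $K$-invariance, even in rank one.
\end{remark}

\end{document}
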